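\documentclass[11pt,a4paper,reqno]{amsart}

\usepackage[margin=25mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\allowdisplaybreaks
\numberwithin{equation}{section}

\newcommand{\BA}{\mathbb{A}}
\newcommand{\BC}{\mathbb{C}}
\newcommand{\BP}{\mathbb{P}}
\newcommand{\BT}{\mathbb{T}}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\CB}{\mathcal{B}}
\newcommand{\CF}{\mathcal{F}}
\newcommand{\CI}{\mathcal{I}}
\newcommand{\CL}{\mathcal{L}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CQ}{\mathcal{Q}}
\newcommand{\Fa}{\mathfrak{a}}
\newcommand{\Fg}{\mathfrak{g}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\sJ}{\mathsf{J}}
\newcommand{\sN}{\mathsf{N}}
\newcommand{\af}{\mathrm{af}}
\newcommand{\red}{\mathrm{red}}
\newcommand{\oB}{\overline{\mathcal{B}}{}}
\newcommand{\hS}{\widehat{S}}
\newcommand{\hY}{\widehat{Y}}
\newcommand{\pair}[2]{\langle #1,\,#2 \rangle}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Def}{Def}
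\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Nil}{Nil}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}

\theoremstyle{plain}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{thm}[lem]{Theorem}
\newtheorem{cor}[lem]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[lem]{Definition}

\begin{document}

\title[Affine $J$-functions and blowup equations]
{The $K$-theoretic $J$-function of affine flag manifolds
and the blowup equations in arbitrary type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Inverse Chevalley formulas for semi-infinite flag manifolds belong to a system of difference equations for the $K$-theoretic $J$-function of $G/B$. We study the $J$-function of the affine flag manifold of an arbitrary simple group $G$. We prove that the normalized affine zastava spaces have rational singularities, and that the affine $J$-function satisfies two explicit difference equations, which determine it from the $J$-function of $G/B$. For the affine Grassmannian, the same method proves the $K$-theoretic blowup equations of Nakajima and Yoshioka for every simple gauge group.
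\end{abstract}

\maketitle

\section{Introduction.}
\label{sec:intro}

Let $G$ be a complex simple algebraic group, assumed simply connected, and let $B \supset H$ be a Borel subgroup and a maximal torus. The equivariant $K$-group of the semi-infinite flag manifold of $G$ is a model for the quantum $K$-theory of $G/B$ \cite{Kat}. Lenart, Naito, Orr, and Sagaki \cite{LNOS}, continuing \cite{KNOS}, computed the action of equivariant scalars on this group in the simply-laced types other than $E_{8}$. Their inverse Chevalley formula describes one part of an action of the nil double affine Hecke algebra \cite{Orr}. This action gives difference equations of two kinds for the $K$-theoretic $J$-function of $G/B$: the $q$-Toda equations in the Novikov variables \cite{GL}, and equations which shift the equivariant parameters. The coefficients of the $J$-function are the characters of the coordinate rings of the zastava spaces, which are the transversal slices to semi-infinite Schubert varieties. This description rests on the fact that zastava spaces have rational singularities \cite{BF,Kat}.

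Braverman and Finkelberg \cite{BF} conjectured that their results on zastava spaces extend from $G/B$ to the \emph{affine} flag manifold, and proved this for $G=SL_{r}$. In the affine setting, the zastava spaces parametrize framed $G$-bundles on the plane with a flag along a line, together with their degenerations \cite{BFG}. Replacing the affine flag manifold by the affine Grassmannian, one obtains the Uhlenbeck spaces, and the $J$-function becomes Nekrasov's $K$-theoretic instanton partition function. The method of \cite{LNOS} starts from minuscule weights and uses a finite Weyl group, so it does not apply here.

In this paper we prove, for every $G$, that the normalized affine zastava spaces have rational singularities, and we establish difference equations which shift the equivariant parameters. The objects involved are the following (see \S\S\ref{subsec:zastava}--\ref{subsec:main}). We write $Z^{d}$ for the normalized Uhlenbeck space of instanton number $d$, and $Z^{\beta}$ for the normalized zastava space of degree $\beta$ in the affine coroot lattice $Q^{\vee} \oplus \BZ c$. The characters $\sN_{d}$ and $\sJ_{\beta}$ of their coordinate rings are functions of $z \in H$ and $q_{1},q_{2} \in \BC^{\ast}$. For $\mu \in Q^{\vee}$ we set $d_{\mu}:=(\mu,\mu)/2$ and
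\begin{equation} \label{eq:subst}
f^{(1,\mu)}:=f(q_{1}^{\mu}z,\,q_{1},\,q_{2}/q_{1}), \qquad
f^{(2,\mu)}:=f(q_{2}^{\mu}z,\,q_{1}/q_{2},\,q_{2}).
\end{equation}
Finally, $\ell_{\mu}$ and $\ell_{\mu}'$ are explicit finite products, and $\kappa$ is an explicit monomial depending on the indices of summation.

\begin{thm}[{= Theorems~\ref{thm:rat} and \ref{thm:main}}] \label{ithm}
Let $G$ be of arbitrary type. The varieties $Z^{d}$ and $Z^{\beta}$ have rational singularities, and
\begin{align}
\sN_{d} & = \sum_{d_{\mu}+d_{1}+d_{2}=d}
 \kappa^{-m}\,\frac{\sN_{d_{1}}^{(1,\mu)}\,\sN_{d_{2}}^{(2,\mu)}}{\ell_{\mu}}
 && \text{for $0 \le m \le h^{\vee}$}, \label{eq:N} \\
\sJ_{\beta} & = \sum_{\mu+d_{\mu}c+\beta_{1}+d_{2}c=\beta}
 \kappa^{-m}\,\frac{\sJ_{\beta_{1}}^{(1,\mu)}\,\sN_{d_{2}}^{(2,\mu)}}{\ell_{\mu}'}
 && \text{for $m=0,1$}, \label{eq:J}
\end{align}
where $h^{\vee}$ is the dual Coxeter number.
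\end{thm}

These equations give finite recursions which compute all $\sN_{d}$, and which compute all $\sJ_{\beta}$ from the $J$-function of $G/B$ (Corollary~\ref{cor:rec}). They also imply that Nekrasov's five-dimensional prepotential exists for every $G$ (Corollary~\ref{cor:reg}).

For $G=SL_{r}$, the equations \eqref{eq:N} are the blowup equations of Nakajima and Yoshioka \cite{NY2}. The extension to other gauge groups was proposed, in cohomology, in \cite[\S9]{NY1}, where it is derived from assumptions on the structure of Uhlenbeck spaces. The conjectural $K$-theoretic version has been used to compute instanton partition functions of exceptional groups \cite{KS}. We know of no earlier proof of \eqref{eq:N} outside type $A$. In gauge theory, \eqref{eq:J} is a blowup equation with a surface defect; cohomological equations of this kind appear in \cite{Nek}, and are proved for $SL_{2}$ in \cite{BFT}. We know of no earlier proof of \eqref{eq:J}. For simply-laced $G$, the theory of Coulomb branches gives a different description of these coordinate rings, and formulas for their characters as infinite sums; see \cite{BFN}, and \cite{MW} for recent work. We do not prove the part of the conjecture of \cite{BF} which asserts that the spaces of \cite{BFG} are already normal.

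The proof in \cite{NY2} uses the smooth moduli space of torsion-free sheaves, which is not available for general $G$. We replace it by two results.
\begin{enumerate}
\item Near a degenerate bundle, the closure of the moduli space of $G$-bundles is formally a product of a vector space and one standard factor for each singular point (Proposition~\ref{prop:local}). This is an analog for surfaces of the formal arc theorem \cite{Dr}.
\item The natural volume form of a zastava space, used already in \cite{BF}, has a pole only along divisors which dominate the configuration space, on every birational model over the zastava space (Lemma~\ref{lem:log}).
\end{enumerate}
The final step, which combines localization on the blown-up plane with the Kawamata--Viehweg vanishing theorem, follows \cite{NY2}. Appendix~\ref{sec:example} works out the first steps of the two recursions.

\section{Basic notation.}

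\subsection{Root systems.}

Let $\Delta \supset \Delta^{+}$ be the roots and positive roots of $\Fg=\mathrm{Lie}(G)$, let $\theta$ be the highest root, and let $Q^{\vee}$ be the coroot lattice. We normalize the invariant form on $Q^{\vee}$ by $(\theta^{\vee},\theta^{\vee})=2$, and write $\mu^{\ast}$ for the weight $(\mu,\,\cdot\,)$. The lattice $Q^{\vee}_{\af}=Q^{\vee} \oplus \BZ c$ has the basis of simple coroots $\alpha_{i}^{\vee}$, $i \in I_{\af}$, where $\alpha_{0}^{\vee}=c-\theta^{\vee}$. Their nonnegative span is $Q^{\vee,+}_{\af}$. For $\beta=\sum b_{i}\alpha_{i}^{\vee}$ we set $|\beta|:=\sum b_{i}$ and $d(\beta):=b_{0}$.

We fix a faithful representation $G \subset SL_{r}$ and a $B$-stable complete flag in $\BC^{r}$, whose successive quotients have weights $\lambda_{1},\dots,\lambda_{r}$. Let $\iota$ be the Dynkin index of this representation. For $\mu \in Q^{\vee}$ we have
\begin{equation} \label{eq:index}
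\sum_{j=1}^{r}\pair{\lambda_{j}}{\mu}\lambda_{j}=\iota\mu^{\ast}, \qquad
\sum_{\alpha \in \Delta}\pair{\alpha}{\mu}\alpha=2h^{\vee}\mu^{\ast}.
\end{equation}

\subsection{Framed bundles.}

Let $S=\BP^{2}=\BA^{2} \sqcup D$, with coordinates $x,y$ on $\BA^{2}$. Let $\hS$ be the blowup of $S$ at the origin, with exceptional curve $C$. We denote by $L$ both the line $y=0$ in $S$ and its proper transform in $\hS$. The surface $\hS \setminus D$ has two charts, with coordinates $(x,y/x)$ and $(x/y,y)$. Their origins are $p_{1} \in L$ and $p_{2} \notin L$.

Let $X$ be $S$ or $\hS$. We treat two cases together.
\begin{itemize}
\item In the \emph{plain case}, a \emph{bundle} on $X$ is a $G$-bundle with a trivialization (the framing) on $D$. Its degree is the integer $d$ such that the associated vector bundle of rank $r$ has $c_{2}=\iota d$.
\item In the \emph{flagged case}, a bundle also has a reduction to $B$ along $L$, which is the standard one at $L \cap D$. Its degree is $\bar{\beta}+dc \in Q^{\vee}_{\af}$, where the line bundle on $L$ associated with a character $\lambda$ of $B$ has degree $-\pair{\lambda}{\bar{\beta}}$.
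\end{itemize}
The letter $\gamma$ denotes a degree of either kind. When a plain degree $d$ is added to a flagged one, it stands for $dc$. We write $\CB^{\gamma}(X)$ for the moduli space of bundles of degree $\gamma$, and $\CB^{\gamma}:=\CB^{\gamma}(S)$.

The infinitesimal automorphisms of a bundle $\CF$ form a locally free sheaf $\Fa_{\CF}$. It consists of the sections of $\Fg_{\CF}(-D)$ which preserve the flag, if there is one. Since $\CF$ is trivial on $D$, it is trivial on a general line. On such a line $\Fa_{\CF}$ is a sum of copies of $\CO(-1)$ and $\CO(-2)$. By Serre duality it follows that
\begin{equation} \label{eq:unobs}
H^{0}(X,\Fa_{\CF})=H^{2}(X,\Fa_{\CF})=0, \qquad H^{2}(\hS,\Fa_{\CF}(-C))=0.
\end{equation}
In particular, $\CB^{\gamma}(X)$ is smooth, with tangent space $H^{1}(X,\Fa_{\CF})$.

\subsection{Characters.}

The torus $\BT=H \times (\BC^{\ast})^{2}$ acts on the framing and on $X$. The functions $x,y$ have weights $q_{1},q_{2}$, and a constant section of weight $\lambda$ of an associated bundle on $D$ has weight $\be^{\lambda}$. We set $\be^{\alpha_{0}}:=q_{2}\be^{-\theta}$.

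A bundle fixed by $H$ reduces to the centralizer of $H$, which is $H$, and its flag is then the standard one. So the only $\BT$-fixed bundle on $S$ is the trivial one. The fixed bundles on $\hS$ are the $H$-bundles $\CF_{\mu}$, $\mu \in Q^{\vee}$, with associated line bundles $\be^{\lambda}\CO(-\pair{\lambda}{\mu}C)$. The degree of $\CF_{\mu}$ is $d_{\mu}$ in the plain case and $\mu+d_{\mu}c$ in the flagged case.

Let $Y$ be a smooth $\BT$-variety with proper fixed locus, and $\CL$ an equivariant line bundle. We write $\chi(Y,\CL)$ for the rational function on $\BT$ given by the fixed point formula. Let $\dagger$ be the involution which inverts all characters. We use three standard properties \cite{Tho}, \cite[\S4]{NY1}.
\begin{enumerate}
\item[(L1)] If $Y$ is proper over an affine variety which a one-parameter subgroup contracts to a point, then $\chi(Y,\CL)=\sum_{i}(-1)^{i}\ch H^{i}(Y,\CL)$.
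\item[(L2)] $\chi(Y,\CO)$ is invariant under equivariant proper birational morphisms.
\item[(L3)] If $\dim Y$ is even, then $\chi(Y,\CL)^{\dagger}=\chi(Y,K_{Y} \otimes \CL^{-1})$, by Serre duality on the fixed locus.
\end{enumerate}

\section{Main results.}

\subsection{Uhlenbeck and zastava spaces.}
\label{subsec:zastava}

We recall three facts. The first is from \cite{KNR} and the others are from \cite{BFG}. The latter paper uses $\BP^{1} \times \BP^{1}$ in place of $S$, which gives the same moduli spaces.
\begin{enumerate}
\item[(B1)] The nontrivial $G$-bundles on $\BP^{1}$ form a prime divisor $\vartheta$ in their moduli stack. If $E$ is the associated vector bundle of rank $r$, the determinant of $R\Gamma(\BP^{1},E(-1))$ defines the divisor $\iota\vartheta$.

\item[(B2)] For $d \ge 0$ and $\beta \in Q^{\vee,+}_{\af}$, the varieties $\CB^{d}$ and $\CB^{\beta}$ are irreducible, of dimensions $2h^{\vee}d$ and $2|\beta|$. In other degrees they are empty.

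\item[(B3)] Restriction to the lines $x=\mathrm{const}$ identifies $\CB^{\beta}$ with the space of based maps of degree $\beta=\sum b_{i}\alpha_{i}^{\vee}$ from the $x$-line to Kashiwara's affine flag scheme. The $i$-th Schubert divisor pulls back to points $w_{i,1},\dots,w_{i,b_{i}} \in \BA^{1}$; for $i=0$ this is the pullback of $\vartheta$. We obtain a morphism $\pi:\CB^{\beta} \to \BA^{\beta}:=\prod_{i}\Sym^{b_{i}}\BA^{1}$. The $i$-th simple root coordinate of the open cell pulls back to a rational function $\varphi_{i}(x)$ with denominator $\prod_{s}(x-w_{i,s})$, vanishing at $\infty$. Let $u_{i,s}$ be its residue at $w_{i,s}$. Over the locus $\BA^{\beta}_{\circ}$ where all $w_{i,s}$ are distinct, $(w,u)$ identifies $\CB^{\beta}$ with the open subset $\prod u_{i,s} \ne 0$ of the smooth variety
\[
Z^{\beta}_{\circ}:=\bigl\{(w,u) \in \BA^{2|\beta|} \mid \text{the $w_{i,s}$ are distinct}\bigr\}\big/\textstyle\prod_{i}\mathfrak{S}_{b_{i}}.
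\]
The weights of $w_{i,s}$ and $u_{i,s}$ are $q_{1}$ and $q_{1}\be^{\alpha_{i}}$.
\end{enumerate}

\begin{dfn}
We set $Z^{d}:=\Spec \BC[\CB^{d}]$ and $Z^{\beta}:=\Spec\bigl(\BC[\CB^{\beta}] \cap \BC[Z^{\beta}_{\circ}]\bigr)$.
\end{dfn}

The Uhlenbeck and zastava spaces of \cite{BFG} are affine, and contain $\CB^{d}$ and $\CB^{\beta} \cup Z^{\beta}_{\circ}$, respectively, with complements of codimension at least two. So $Z^{d}$ and $Z^{\beta}$ are their normalizations. Our proofs do not use this identification.

\begin{thm}[to be proved in Section~\ref{sec:rat}] \label{thm:rat}
For every $G$, the schemes $Z^{d}$ and $Z^{\beta}$ are normal affine varieties with rational singularities. In particular, they are Cohen--Macaulay.
\end{thm}

The dilations of $\BA^{2}$ contract these varieties to a point, called the vertex (see \S\ref{subsec:boundary}). Hence $\sN_{d}:=\ch\BC[Z^{d}]$ and $\sJ_{\beta}:=\ch\BC[Z^{\beta}]$ are rational functions on $\BT$. If $d(\beta)=0$, then $Z^{\beta}$ is a zastava space of $G/B$, and $\sJ_{\beta}$ is a coefficient of the $J$-function of $G/B$.

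\subsection{The difference equations.}
\label{subsec:main}

For $\mu \in Q^{\vee}$, $\alpha \in \Delta$, and $e \in \{0,1\}$, we set
\begin{equation} \label{eq:ell}
\ell^{e}_{\mu,\alpha}:=
\prod_{\substack{i \ge 0,\ j \ge e \\ i+j<\pair{\alpha}{\mu}}}(1-\be^{-\alpha}q_{1}^{-i}q_{2}^{-j})
\prod_{\substack{i<0,\ j<e \\ i+j \ge \pair{\alpha}{\mu}}}(1-\be^{-\alpha}q_{1}^{-i}q_{2}^{-j}),
\end{equation}
and
\begin{equation}
\ell_{\mu}:=\prod_{\alpha \in \Delta}\ell^{0}_{\mu,\alpha}, \qquad
\ell_{\mu}':=\prod_{\alpha \in \Delta^{+}}\ell^{0}_{\mu,\alpha}\ell^{1}_{\mu,-\alpha}, \qquad
\kappa:=\be^{\mu^{\ast}}(q_{1}q_{2})^{d_{\mu}}q_{1}^{d_{1}}q_{2}^{d_{2}}.
\end{equation}
The sums in \eqref{eq:N} and \eqref{eq:J} run over $\mu \in Q^{\vee}$, $d_{1},d_{2} \ge 0$, and $\beta_{1} \in Q^{\vee,+}_{\af}$, with $d_{1}:=d(\beta_{1})$ in \eqref{eq:J}. They are finite.

\begin{thm} \label{thm:main}
For every $G$, equation \eqref{eq:N} holds for all $d \ge 0$ and all integers $0 \le m \le h^{\vee}$, and equation \eqref{eq:J} holds for all $\beta \in Q^{\vee,+}_{\af}$ and $m=0,1$.
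\end{thm}

Since $h^{\vee} \ge 2$, linear combinations of these equations give the following.

\begin{cor} \label{cor:rec}
Let $d \ge 1$ and $d(\beta)=d$. With the same ranges of summation,
\begin{align}
\sN_{d} & = \sum \frac{(1-q_{1}^{d}/\kappa)(1-q_{2}^{d}/\kappa)}{(1-q_{1}^{d})(1-q_{2}^{d})}\cdot
 \frac{\sN_{d_{1}}^{(1,\mu)}\sN_{d_{2}}^{(2,\mu)}}{\ell_{\mu}}, \label{eq:recN} \\
\sJ_{\beta} & = \sum \frac{1-q_{1}^{d}/\kappa}{1-q_{1}^{d}}\cdot
 \frac{\sJ_{\beta_{1}}^{(1,\mu)}\sN_{d_{2}}^{(2,\mu)}}{\ell_{\mu}'}. \label{eq:recJ}
\end{align}
The terms with $d_{1}=d$ vanish in both sums, and the term with $d_{2}=d$ vanishes in the first. Hence these formulas determine all $\sN_{d}$ from $\sN_{0}=1$, and all $\sJ_{\beta}$ from the $J$-function of $G/B$.
\end{cor}

\begin{cor} \label{cor:reg}
Set $q_{i}=\exp\epsilon_{i}$ and $F=\sum_{d \ge 1}F_{d}t^{d}:=\epsilon_{1}\epsilon_{2}\log\sum_{d \ge 0}\sN_{d}t^{d}$. Then each $F_{d}$ lies in $\BC(H)[\![\epsilon_{1},\epsilon_{2}]\!]$.
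\end{cor}

\begin{proof}
We follow the induction on $d$ in \cite{NY2}. Write $F^{(i)}:=F^{(i,0)}$ and $\nabla_{i}f:=(f(q_{i}^{\mu}z,q_{i}^{-m}t)-f(z,t))/\epsilon_{i}$. By \eqref{eq:N}, the series
\[
\sum_{\mu \in Q^{\vee}}\frac{t^{d_{\mu}}\be^{-m\mu^{\ast}}(q_{1}q_{2})^{-md_{\mu}}}{\ell_{\mu}}
\exp\frac{\nabla_{1}F^{(1)}-\nabla_{2}F^{(2)}}{\epsilon_{2}-\epsilon_{1}}
\]
is the same for $m=0,1,2$. Since $F$ is symmetric in $\epsilon_{1},\epsilon_{2}$, the induction hypothesis shows that the $F_{d'}$ with $d'<d$ contribute regular terms. Hence $(a_{1,m}F_{d}^{(1)}-a_{2,m}F_{d}^{(2)})/(\epsilon_{2}-\epsilon_{1})$ is regular for $m=1,2$, where $a_{i,m}=(q_{i}^{-md}-1)/\epsilon_{i}$. We have $a_{i,2}=(1+q_{i}^{-d})a_{i,1}$. Eliminating $F_{d}^{(2)}$, we find that the product of $F_{d}^{(1)}$ with the unit $a_{1,1}(q_{1}^{-d}-q_{2}^{-d})/(\epsilon_{2}-\epsilon_{1})$ is regular.
\end{proof}

\subsection{Spaces of sheaves.}
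\label{subsec:sheaves}

A \emph{framed sheaf} on $X$ is a torsion-free sheaf $E$ of rank $r$ with $c_{1}=0$, locally free near $D$ and trivialized on $D$. In the flagged case it also has a chain $E=E_{0} \supset E_{1} \supset \cdots \supset E_{r}=E(-L)$, which near $L \cap D$ comes from a complete flag of subbundles of $E|_{L}$, standard at $L \cap D$. In families, $E$ and the quotients $E/E_{j}$ are required to be flat. A point is \emph{singular} if some $E_{j}$ is not locally free there.

Framed sheaves with fixed Chern classes have a fine quasi-projective moduli scheme $M(X)$. In the plain case, see \cite[\S\S2--3]{NY1}. In the flagged case it is a locally closed subscheme of a relative flag-Quot scheme over the plain one. For $X=S$ these are the Gieseker spaces \cite{Nak} and the affine Laumon spaces \cite{FR}, and the following is known from these references.
\begin{enumerate}
\item[(M)] There is an equivariant projective morphism from $M(S)$ to an affine variety $M_{0}$, which the dilations of $\BA^{2}$ contract to a point. The image of a framed sheaf determines its singular points and the framed chain of double duals $E_{j}^{\vee\vee}$.
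\end{enumerate}

Let $M_{G}(X) \subset M(X)$ be the subfunctor of families which, away from their singular points, are associated with a family of bundles. This is a closed subscheme, and the family of bundles is unique. To see this, choose multilinear forms $\tau$ on $\BC^{r}$ whose orbit map is a closed embedding of the affine variety $SL_{r}/G$. By Hartogs' theorem, a reduction to $G$ is a collection of maps $E^{\otimes a} \to \CO$ which equal $\tau$ on $D$ and satisfy the equations of the orbit at nonsingular points. Restriction to a general line shows that $\Hom(E^{\otimes a},\CO(-D))=0$. So restriction to $D$ is a closed embedding of the linear scheme $\Hom(E^{\otimes a},\CO)$ into a trivial vector bundle over $M(X)$. Hence the extensions of $\tau$ are unique, and exist over a closed subscheme. The equations of the orbit, and those of $G/B$ in the flag manifold of $\BC^{r}$, hold if and only if their Taylor coefficients at $L \cap D$ vanish. This is again a closed condition.

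Thus $\CB^{\gamma}(X)$ is open in $M_{G}(X)$. We denote its closure by $\oB^{\gamma}(X)$, and set $\oB^{\gamma}:=\oB^{\gamma}(S)$.

The bundle defined by a point of $M_{G}(X)$ extends uniquely across the singular points, because $SL_{r}/G$ is affine and $G/B$ is proper. We call this extension the \emph{saturation}. For a bundle $\CF$ and a finite set $\Xi \subset X \setminus D$, let $\CQ(\CF,\Xi) \subset M_{G}(X)$ be the set of framed sheaves which have saturation $\CF$ and are nonsingular outside $\Xi$. For fixed Chern classes, these are parametrized by a reduced closed subscheme of a product of punctual Quot schemes. Its map to $M_{G}(X)$ is a proper monomorphism, since framed bundles have no automorphisms. So $\CQ(\CF,\Xi)$ is closed and projective, and the universal family over it is constant outside $\Xi$. We write $\CQ_{0}$ for $\CQ(\CF,\Xi)$ when $\CF$ is the trivial bundle on $S$ and $\Xi$ is the origin.

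We use Temkin's resolution of singularities \cite{Tem}. It is defined for reduced noetherian quasi-excellent schemes over $\mathbb{Q}$, is a sequence of blowups with centers over the singular locus, and commutes with regular morphisms. We call it the \emph{canonical resolution}. Let $Y$ and $\hY$ be the canonical resolutions of $\oB^{\gamma}$ and $\oB^{\gamma}(\hS)$. They are $\BT$-varieties.

\subsection{Outline of the proof of Theorem~\ref{thm:main}.}
\label{subsec:outline}

We call a point of $X$ \emph{flagged} if we are in the flagged case and the point lies on $L$, and \emph{plain} otherwise.

\begin{prop}[to be proved in Section~\ref{sec:local}] \label{prop:local}
Let $\CF$ be a bundle on $X$, let $\Xi=\{p_{1},\dots,p_{k}\}$, and set $V:=H^{1}(X,\Fa_{\CF})$. Assume that either
\begin{enumerate}
\item[\rm (a)] $X=S$, and $\CF$ and $\Xi \subset \BA^{2}$ are arbitrary, or
\item[\rm (b)] $X=\hS$, $\CF=\CF_{\mu}$, and $\Xi$ consists of the two fixed points of $C$.
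\end{enumerate}
Then the formal completion of $\oB^{\gamma}(X)$ along $\CQ(\CF,\Xi)$ is isomorphic to the completion of
\begin{equation} \label{eq:product}
\bigsqcup_{\deg\CF+\gamma_{1}+\cdots+\gamma_{k}=\gamma}V \times \oB^{\gamma_{1}} \times \cdots \times \oB^{\gamma_{k}}
\end{equation}
along $0 \times \CQ_{0} \times \cdots \times \CQ_{0}$. Here $\gamma_{i}$ is flagged or plain according as $p_{i}$ is. The isomorphism preserves the locus of singular sheaves and the colengths at each $p_{i}$, and it lifts to the completions of the canonical resolutions. In case {\rm (b)} it is $\BT$-equivariant, where $\BT$ acts on $\oB^{\gamma_{i}}$ through the substitution $(i,\mu)$ of \eqref{eq:subst}.
\end{prop}

From this we deduce Theorem~\ref{thm:rat}, and also that $Y$ is a resolution of $Z^{\gamma}$. Now fix $\gamma$, and for $m \in \BZ$ let $\Phi_{m}$ denote the right-hand side of \eqref{eq:N} or \eqref{eq:J}.

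\begin{prop}[to be proved in Section~\ref{sec:blowup}] \label{prop:blowup}
There exist a proper birational morphism $\hY \to Z^{\gamma}$ and an effective $\BT$-stable divisor $\Theta$ on $\hY$ such that $-\Theta$ is nef over $Z^{\gamma}$ and $\chi(\hY,\CO(m\Theta))=\Phi_{m}$ for all $m \in \BZ$.
\end{prop}

By Theorem~\ref{thm:rat} and (L1), we obtain
\begin{equation} \label{eq:zero}
\Phi_{0}=\ch\BC[Z^{\gamma}].
\end{equation}
By (L3) and the relative Kawamata--Viehweg vanishing theorem for the birational morphism $\hY \to Z^{\gamma}$, we also have
\begin{equation} \label{eq:KV}
\Phi_{m}^{\dagger}=\ch H^{0}(\hY,K_{\hY}(-m\Theta)) \qquad \text{for $m \ge 0$}.
\end{equation}

\begin{prop}[to be proved in Section~\ref{sec:forms}] \label{prop:forms}
We have $H^{0}(\hY,K_{\hY}(-m\Theta))=H^{0}(\hY,K_{\hY})$ for $m=h^{\vee}$ in the plain case, and for $m=1$ in the flagged case.
\end{prop}

The spaces in \eqref{eq:KV} decrease as $m$ grows. So Proposition~\ref{prop:forms} gives $\Phi_{m}=\Phi_{0}$ in the stated ranges, and Theorem~\ref{thm:main} follows from \eqref{eq:zero}.

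\section{Proof of Proposition~\ref{prop:local}.}
\label{sec:local}

Choose an affine open neighborhood $U_{i}$ of $p_{i}$ which avoids $D$ and the other points of $\Xi$, and which avoids the flag if $p_{i}$ is plain. We identify $U_{i}$ with a neighborhood of the origin in $S$, by a translation in case (a) and by the $i$-th chart in case (b). We also trivialize $\CF$ on $U_{i}$, so that the flag is the standard one if $p_{i}$ is flagged. In case (a) this is possible because $G$-bundles on $\BA^{2}$ are trivial \cite{Rag} and every map $\BA^{1} \to G/B$ lifts to $G$. In case (b) we use the local equation of $C$, which has weight $q_{i}$. Then $\BT$ acts on $\CF_{\mu}|_{U_{i}}$ as it does on the trivial bundle, after the substitution $(i,\mu)$.

\subsection{Bundles on the punctured surface.}

For a finitely generated $\BC$-algebra $R$, let $\Def(R)$ be the set of isomorphism classes of bundles on $(X \setminus \Xi) \times \Spec R$ whose restriction over $R_{\red}$ is isomorphic to the constant family $\CF$. Write $\Fa=\Fa_{\CF}$, and set
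\[
W:=H^{1}(X \setminus \Xi,\Fa), \qquad W_{i}:=H^{1}(U_{i} \setminus p_{i},\Fa)=H^{2}_{p_{i}}(\Fa).
\]
By \eqref{eq:unobs} and the local cohomology sequence, $\Fa$ has no $H^{0}$ and no $H^{2}$ on $X \setminus \Xi$, and there is an exact sequence
\begin{equation} \label{eq:W}
0 \to V \to W \to \textstyle\bigoplus_{i}W_{i} \to 0.
\end{equation}
Hence the objects of $\Def(R)$ have no automorphisms. Moreover, if $I \subset \Nil(R)$ is an ideal killed by $\Nil(R)$, then every fiber of $\Def(R) \to \Def(R/I)$ is a torsor under $W \otimes I$.

For a vector space $W'$ of countable dimension, let $\widehat{W}'$ denote the functor $R \mapsto W' \otimes \Nil(R)$. It is the union of an increasing sequence of Artin local schemes, each a small extension of the previous one. By the description of the fibers just given and induction on the order of nilpotence of $\Nil(R)$, a morphism $\widehat{W}' \to \Def$ is an isomorphism as soon as its tangent map $W' \to W$ is bijective.

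Let $\Def_{i}$ be the same functor for the trivial bundle on $S$ punctured at the origin, flagged or plain according as $p_{i}$ is. For the trivial bundle the first term of \eqref{eq:W} vanishes, so the tangent space of $\Def_{i}$ is $W_{i}$. There are no obstructions. Lifting through successive small extensions, we therefore obtain a family $\CF_{i}$ over $\widehat{W}_{i}$ which induces an isomorphism $\widehat{W}_{i} \cong \Def_{i}$.

Next we construct a family of bundles on $X \setminus \Xi$ over $\widehat{V} \times \prod_{i}\widehat{W}_{i}$, together with isomorphisms to $\CF_{i}$ on $U_{i} \setminus p_{i}$ for all $i$. We begin with the universal first-order deformation of $\CF$ on $X$, which is trivial on the affine sets $U_{i}$. Suppose that the family and the isomorphisms have been constructed over one Artin subscheme, and let $I$ be its ideal in the next one. Lift the family arbitrarily. The obstruction to lifting the isomorphisms lies in $\bigoplus_{i}W_{i} \otimes I$. Changing the lift by an element of $W \otimes I$ changes the obstruction by the image of that element. By \eqref{eq:W}, we can make the obstruction vanish. This completes the construction.

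The tangent map $V \oplus \bigoplus_{i}W_{i} \to W$ of this family is the inclusion on $V$, and induces the identity on $\bigoplus_{i}W_{i}$. So it is bijective, and we obtain
\begin{equation} \label{eq:Def}
\Def \cong \widehat{V} \times \textstyle\prod_{i}\Def_{i},
\end{equation}
together with isomorphisms between the corresponding bundles on each $U_{i} \setminus p_{i}$.

In case (b), we choose $\BT$-stable Artin subschemes and perform each step with equivariant bundles. The deformation and obstruction spaces are then replaced by their $\BT$-invariant parts. Taking invariants is exact, so the construction goes through, and \eqref{eq:Def} is equivariant.

\subsection{Extension across the punctures.}

An $R$-point of the completion of $M_{G}(X)$ along $\CQ(\CF,\Xi)$ consists of an element of $\Def(R)$ and an extension of the associated chain of vector bundles across $\Xi$ to a family of framed sheaves. The set of extensions across $p_{i}$ depends only on the restriction to $U_{i} \setminus p_{i}$. Therefore \eqref{eq:Def} identifies this completion, taken over all Chern classes, with the product of $\widehat{V}$ and $k$ completions of spaces $M_{G}(S)$ along $\CQ_{0}$. It also identifies the universal sheaves on each $U_{i}$, and hence preserves colengths.

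Each universal sheaf $E_{j}$ has a locally free resolution of length one. So $\mathcal{E}xt^{1}(E_{j},\CO)$ commutes with base change, and its support is finite over $M_{G}(X)$. Let $\CI$ be the zeroth Fitting ideal of the direct image of $\bigoplus_{j}\mathcal{E}xt^{1}(E_{j},\CO)$. It defines the locus of singular sheaves. Under our isomorphism, $\CI$ has the same radical as the product of the corresponding ideals of the $k$ factors. The closure of the locus of bundles is defined by the ideal of $\CI$-power torsion, whose formation commutes with completion. So the isomorphism matches these closures.

The degree $\bar{\beta}+dc$ is determined by
\[
\chi(E(-D))=-\iota d, \qquad \chi\bigl((E_{j-1}/E_{j})(-D)\bigr)=-\pair{\lambda_{j}}{\bar{\beta}},
\]
where $\chi$ is the ordinary Euler characteristic, and these formulas hold on both surfaces. Since colengths are preserved, degrees add as in \eqref{eq:product}.

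Finally, the completion of a finitely generated $\BC$-algebra along an ideal is excellent, and the completion map is regular. So the isomorphism lifts uniquely to the completions of the canonical resolutions, and in case (b) the lift is equivariant. This proves Proposition~\ref{prop:local}.

\section{Proof of Theorem~\ref{thm:rat}.}
\label{sec:rat}

\subsection{The boundary.}
\label{subsec:boundary}

Set $Z=Z(\gamma):=\Spec H^{0}(Y,\CO)$; we will show that $Z=Z^{\gamma}$. By (M), $Z$ is a normal affine variety, finite over $M_{0}$, and dilations contract it to a vertex. The morphism $Y \to Z$ is projective and birational, and $\CB^{\gamma}$ is an open subset of $Z$ whose complement is the image of the singular sheaves. The preimage of $\CQ(\CF,\Xi)$ in $Y$ is projective and, by (M), is a union of fibers of $Y \to Z$. So its connected components are fibers. The preimage of $\CQ_{0}$ is $\BT$-stable and contains the fixed points, so it is the fiber over the vertex. In particular, it is nonempty.

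Let $\zeta \in Z$ be the image of a framed sheaf with saturation $\CF$ and singular set $\Xi=\{p_{1},\dots,p_{k}\}$. By Proposition~\ref{prop:local} and the theorem on formal functions, there are nonzero degrees $\gamma_{i}$ and an isomorphism
\begin{equation} \label{eq:germ}
\widehat{\CO}_{Z,\zeta} \cong \widehat{\CO}_{V \times Z(\gamma_{1}) \times \cdots \times Z(\gamma_{k}),\,0}
\end{equation}
which matches the complements of the loci of bundles.

Only finitely many points $\zeta$ correspond to a given pair $(\CF,\Xi)$. The bundle $\CF$ varies in a family of dimension $\dim V$, a flagged point varies in a line, and a plain point varies in a plane. Hence the locus of points $\zeta$ with given $\gamma_{1},\dots,\gamma_{k}$ has codimension at least
\begin{equation} \label{eq:codim}
\sum_{p_{i}\ \mathrm{flagged}}(2|\gamma_{i}|-1)+\sum_{p_{i}\ \mathrm{plain}}(2h^{\vee}\gamma_{i}-2).
\end{equation}

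\subsection{The plain case.}
\label{subsec:plain}

By \eqref{eq:codim}, the complement of $\CB^{d}$ in $Z$ has codimension at least two, so $Z=Z^{d}$. The smooth variety $M(S)$ has a symplectic form of weight $q_{1}q_{2}$, given by the trace, Serre duality, and $dx \wedge dy$. Its restriction to $\CB^{d}$ is nondegenerate, because the trace form is nondegenerate on $\Fg \subset \mathfrak{gl}_{r}$. The top exterior power $\Omega$ of this restriction generates the canonical sheaf of $Z$, and it extends to $Y$ since $Y$ maps to $M(S)$. Thus $Z$ has canonical, and hence rational, singularities \cite[Theorem~5.22]{KM}.

Moreover, $H^{0}(Y,K_{Y})=\BC[Z]\,\Omega$. By (L3) and the Grauert--Riemenschneider vanishing theorem,
\begin{equation} \label{eq:dual}
\sN_{d}^{\dagger}=(q_{1}q_{2})^{h^{\vee}d}\,\sN_{d}.
\end{equation}

\subsection{The flagged case.}

Let $\gamma=\beta \ne 0$ and $n:=|\beta|$.

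\begin{lem} \label{lem:generic}
The morphism $\pi$ extends to $Z$, and $\pi^{-1}(\BA^{\beta}_{\circ})=Z^{\beta}_{\circ}$. The complement of $\CB^{\beta} \cup Z^{\beta}_{\circ}$ in $Z$ has codimension at least two. In particular, $Z=Z^{\beta}$.
\end{lem}

\begin{proof}
The construction in (B3) applies to all lines $x=\mathrm{const}$ which avoid the singular points. It gives a map to the affine flag scheme from an open subset of $Y \times \BP^{1}$ which contains $Y \times \infty$ and whose complement has codimension at least two. The pullbacks of the Schubert divisors extend to divisors disjoint from $Y \times \infty$. So $\pi$ extends to $Y$. The Taylor coefficients of the $\varphi_{i}$ at $\infty$ are regular on $Y$, and hence so are the coefficients of their numerators. We obtain a birational morphism $\psi$ from $Y_{\circ}:=\pi^{-1}(\BA^{\beta}_{\circ}) \subset Y$ to $Z^{\beta}_{\circ}$.

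Let $b_{i}>0$, $\CF \in \CB^{\beta-\alpha_{i}^{\vee}}$, and $p \in L \setminus D$. By Proposition~\ref{prop:local}, there is a point of $Y$ with saturation $\CF$ and singular set $\{p\}$. Any such point has the same functions $\varphi_{j}$ as $\CF$, and its image under $\pi$ is $\pi(\CF)$ together with the point $x(p)$ of color $i$. So, if these points are distinct, its image under $\psi$ is obtained from the coordinates $(w,u)$ of $\CF$ by adding the pair $(x(p),0)$. It follows that the image of $\psi$ contains every point of codimension one. Since $Z^{\beta}_{\circ}$ is normal and affine, $H^{0}(Y_{\circ},\CO)=\BC[Z^{\beta}_{\circ}]$. This proves the first assertion.

By \eqref{eq:codim}, a general point of a divisor in $Z \setminus \CB^{\beta}$ is of the kind just considered, with $(\CF,p)$ general. So it lies over $\BA^{\beta}_{\circ}$.
\end{proof}

Let $\partial \subset Z$ be the closure of the normal crossing divisor $\prod u_{i,s}=0$ of $Z^{\beta}_{\circ}$. It is the union of all divisors in $Z \setminus \CB^{\beta}$. It is stable under dilations, so it contains the vertex. Applying this to a flagged factor in \eqref{eq:germ}, we obtain the following.

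\begin{lem} \label{lem:online}
Every point of $Y$ with a singular point on $L$ is mapped into $\partial$.
\end{lem}

Now consider the rational top form
\[
\Omega:=\bigwedge_{i,s}\Bigl(dw_{i,s} \wedge \frac{du_{i,s}}{u_{i,s}}\Bigr).
\]
It is invariant under $\prod_{i}\mathfrak{S}_{b_{i}}$, so it is defined on $Z$. It has weight $q_{1}^{n}$.

\begin{lem} \label{lem:log}
Let $\Sigma$ be a prime divisor on a smooth variety with a birational morphism to $Z$. Then
\begin{equation} \label{eq:log}
1+\ord_{\Sigma}\Omega \ge \ord_{\Sigma}\textstyle\prod_{s}w_{0,s}.
\end{equation}
If $\Sigma$ does not dominate $\BA^{\beta}$, then $\ord_{\Sigma}\Omega \ge 0$.
\end{lem}

\begin{proof}
Pass to the finite extension of the function field generated by the $w_{i,s}$, and let $\Sigma'$ be a divisor above $\Sigma$ on the normalization. Both sides of \eqref{eq:log} are multiplied by the ramification index. The $w_{i,s}$ are integral over $\BC[Z]$, so they are regular at $\Sigma'$. The form $\Omega/\prod_{s}w_{0,s}$ is a product of regular one-forms and of forms $df/f$. Hence it has at most a simple pole along $\Sigma'$, which proves \eqref{eq:log}.

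If $\Sigma$ does not dominate $\BA^{\beta}$, then $\bigwedge dw_{i,s}$ restricts to zero on $\Sigma'$. It is therefore the product of a local equation of $\Sigma'$ and a form with logarithmic poles. The same then holds for $\Omega$. So $1+\ord_{\Sigma'}\Omega>0$, and hence $1+\ord_{\Sigma}\Omega>0$.
\end{proof}

\begin{lem} \label{lem:K}
The divisor of $\Omega$ on $Z$ is $-\partial$.
\end{lem}

\begin{proof}
This is clear on $Z^{\beta}_{\circ}$, and $\Omega$ is regular on $\CB^{\beta}$ by Lemma~\ref{lem:log}. By Lemma~\ref{lem:generic}, it remains to show that $\Omega$ has no zero on $\CB^{\beta}$.

Let $\Fa' \subset \Fa_{\CF}$ be the subsheaf of sections which take values in the nilradical along $L$. The quotient is a sum of copies of $\CO_{L}(-1)$, so $H^{1}(\Fa')=H^{1}(\Fa_{\CF})$. The form $dx \wedge dy/y$ has divisor $-L-2D$ and weight $q_{1}$. Together with the Killing form, it identifies $\Fa_{\CF}^{\vee} \otimes K_{S}$ with $\Fa'$. By Serre duality, the cotangent bundle of $\CB^{\beta}$ is isomorphic to the tangent bundle twisted by $q_{1}$. Taking determinants, we obtain a nowhere vanishing section $\sigma$ of $K^{\otimes 2}_{\CB^{\beta}}$ of weight $q_{1}^{2n}$.

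The function $f:=\Omega^{2}/\sigma$ is $\BT$-invariant and regular on $\CB^{\beta}$, and it is invertible on $\CB^{\beta} \cap Z^{\beta}_{\circ}$. So it is a function of $w$ times a monomial in $u$. By symmetry, the exponent of $u_{i,s}$ depends only on $i$. The characters $q_{1}$ and $\be^{\alpha_{i}}$, $i \in I_{\af}$, are independent, so all these exponents vanish. Thus $f$ is regular on $Z^{\beta}_{\circ}$, and hence on $Z$. An invariant function on $Z$ is constant.
\end{proof}

Let $\delta$ be an equation of $\BA^{\beta} \setminus \BA^{\beta}_{\circ}$, and set $g:=\delta^{-a}\prod u_{i,s}$. For $a \gg 0$, we have $\Div g=\partial-\partial'$, where $\partial'$ is effective and does not meet $Z^{\beta}_{\circ}$. For a rational number $0<\varepsilon<1$, the divisor $\partial_{\varepsilon}:=\partial-\varepsilon\Div g$ is effective, and $K_{Z}+\partial_{\varepsilon}$ is $\mathbb{Q}$-Cartier by Lemma~\ref{lem:K}.

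Fix a log resolution of $(Z,\partial+\partial')$. The log discrepancy of $(Z,\partial_{\varepsilon})$ at a prime divisor $\Sigma$ on it is
\[
1+\ord_{\Sigma}\Omega+\varepsilon\ord_{\Sigma}g.
\]
If $\Sigma$ does not dominate $\BA^{\beta}$, this is positive for small $\varepsilon$, by Lemma~\ref{lem:log}. If $\Sigma$ dominates $\BA^{\beta}$, its center meets $Z^{\beta}_{\circ}$. There $\partial_{\varepsilon}=(1-\varepsilon)\partial$ has normal crossings, so the log discrepancy is again positive. Only finitely many $\Sigma$ occur in $\Div g$. Therefore $(Z,\partial_{\varepsilon})$ is Kawamata log terminal for small $\varepsilon$, and $Z$ has rational singularities by \cite[Theorem~5.22]{KM}. This proves Theorem~\ref{thm:rat}.

\section{Proof of Proposition~\ref{prop:blowup}.}
\label{sec:blowup}

\subsection{The morphism to $Z^{\gamma}$.}

Pullback identifies $\CB^{\gamma}$ with the open subset of $\CB^{\gamma}(\hS)$ of bundles which are trivial on $C$. By \eqref{eq:unobs}, the map $H^{1}(\hS,\Fa_{\CF}) \to H^{1}(C,\Fg_{\CF}|_{C})$ is surjective. So restriction to $C$ is a smooth morphism to the stack of $G$-bundles on $C$, and by (B1) this open subset is dense.

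Let $R$ be a discrete valuation ring with fraction field $K$. A $K$-point of $\CB^{\gamma}(X)$ extends to an $R$-point of $M(X)$ if and only if its framed chain of vector bundles extends to an open subset of $X_{R}$ containing $X_{K} \cup D_{R}$. Indeed, the complement of such an open subset has codimension at least two. The reflexive extensions of the $E_{j}$ are flat over $R$ with torsion-free special fibers. The inclusions between them therefore remain injective on the special fiber, so their quotients are flat as well.

For a $K$-point of $\CB^{\gamma}$, this condition is the same on $S$ and on $\hS$. By the valuative criterion, the closure of $\CB^{\gamma}$ in $Y \times \hY$ is proper over both factors. It follows that $H^{0}(\hY,\CO)=H^{0}(Y,\CO)$, and that the resulting morphism $\hY \to Z^{\gamma}$ is proper and birational.

\subsection{The divisor $\Theta$.}

Let $E$ be the universal sheaf on $\hS \times \hY$. Let $\Lambda \ne L$ be the proper transform of a line $\xi=0$ through the origin. The direct images on $\hY$ of $E \otimes \CO_{C}(-1)$ and $E \otimes \CO_{\Lambda}(-1)$ are two-term perfect complexes of rank zero. They are acyclic at a general point of $\CB^{\gamma}$; for $\Lambda$, this follows by translating along $L$. Their determinants define effective divisors $\Theta_{C}$ and $\Theta_{\Lambda}$, whose line bundles are the inverse determinants of cohomology.

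The sheaves $E(-2D)$ and $E(-D)$ have cohomology only in degree one, and the natural map between their first direct images is an isomorphism. So multiplication by $\xi$ gives an endomorphism $A_{\xi}$ of a vector bundle on $\hY$. Its cone is, up to shift, the direct image of $E \otimes \CO_{\Lambda+C}(-D)$. Since $\CO_{\Lambda+C}(-D)$ is an extension of $\CO_{\Lambda}(-1)$ by $\CO_{C}(-1)$, we obtain
\begin{equation} \label{eq:theta}
\Theta_{C}+\Theta_{\Lambda}=\Div(\det A_{\xi}).
\end{equation}

We claim that $\Theta:=\Theta_{C}/\iota$ is an integral divisor. By (B1), applied to the lines $\xi=\mathrm{const}$, the characteristic polynomial of $A_{\xi}$ over $\CB^{\gamma}$ is the $\iota$-th power of a monic polynomial. So the right-hand side of \eqref{eq:theta} is divisible by $\iota$. By (B1) again, $\Theta_{\Lambda}$ is divisible by $\iota$ on the open subset of $\hY$ where no singular point lies on $\Lambda$. These open subsets cover $\hY$ as $\Lambda$ varies, which proves the claim. In the flagged case, taking $\xi=x$ in \eqref{eq:theta} and using (B3), we also obtain
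\begin{equation} \label{eq:thetaw}
\Theta \le \Div\textstyle\prod_{s}w_{0,s}.
\end{equation}

Let $\Gamma$ be a smooth projective curve mapping to $\hY$. For general $\Lambda$, the restriction $E'$ of $E$ to $\Lambda \times \Gamma$ is torsion-free with $c_{1}=0$. It is trivial on $(\Lambda \cap D) \times \Gamma$, and hence semistable on a general fiber over $\Lambda$. Bogomolov's theorem \cite[\S7.3]{HL} gives $c_{2}(E') \ge 0$. By \eqref{eq:theta} and the Riemann--Roch theorem,
\[
-\iota\,\Theta \cdot \Gamma=\Theta_{\Lambda} \cdot \Gamma=c_{2}(E') \ge 0.
\]
Thus $-\Theta$ is nef over $Z^{\gamma}$.

\subsection{Localization.}

Every fixed point of $\hY$ lies over $\CQ(\CF_{\mu},\{p_{1},p_{2}\})$ for some $\mu$. We first compute $V_{\mu}:=H^{1}(\hS,\Fa_{\CF_{\mu}})$.

The cohomology of $\CO(-aC)/\CO(-(a+1)C)$ has a basis of monomials $x^{i}y^{j}$ with $i+j=a$. Those with $i,j \ge 0$ span $H^{0}$, and those with $i,j<0$ span $H^{1}$. The sheaves $\CO(-D)$ and $\CO(-2D)$ are acyclic, and $\CO(-L)=y\,\CO(C-D)$. It follows that, for $e \in \{0,1\}$, the space $H^{1}(\hS,\CO(-nC-eL-D))$ has a basis of monomials $x^{i}y^{j}$ with
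\[
i \ge 0,\ j \ge e,\ i+j<n \qquad \text{or} \qquad i<0,\ j<e,\ i+j \ge n.
\]
The $\alpha$-component of $\Fa_{\CF_{\mu}}$ has $n=\pair{\alpha}{\mu}$, and has $e=1$ precisely when we are in the flagged case and $\alpha$ is negative. The Cartan component is acyclic. By \eqref{eq:ell}, $\chi(V_{\mu},\CO)$ equals $1/\ell_{\mu}$ in the plain case and $1/\ell_{\mu}'$ in the flagged case.

The contribution of a fixed component to the fixed point formula depends only on its formal neighborhood. Consider the fixed components of $\hY$ which correspond, under Proposition~\ref{prop:local}, to a given triple $(\mu,\gamma_{1},\gamma_{2})$. Their total contribution to $\chi(\hY,\CO)$ is $\chi(Y',\CO)$, where $Y'$ is the canonical resolution of $V_{\mu} \times \oB^{\gamma_{1}} \times \oB^{\gamma_{2}}$. By (L2), we may replace $Y'$ by the product of the resolutions of the factors. By Theorem~\ref{thm:rat} and (L1), the contribution is therefore
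\[
\chi(V_{\mu},\CO)\,(\ch\BC[Z^{\gamma_{1}}])^{(1,\mu)}\,(\ch\BC[Z^{\gamma_{2}}])^{(2,\mu)},
\]
which is the corresponding term of $\Phi_{0}$.

It remains to restrict $\CO(\Theta)$ to these components. There $E$ is a subsheaf of $\bigoplus_{j}\be^{\lambda_{j}}\CO(-n_{j}C)$, where $n_{j}=\pair{\lambda_{j}}{\mu}$. The quotient is $T_{1} \oplus T_{2}$, with $T_{i}$ of length $\iota d_{i}$ and supported at $p_{i}$. We have $\CO(-\Theta_{C})=\det R\Gamma(E \otimes \CO_{C}(C))$. The $j$-th line bundle contributes the character $\be^{n_{j}\lambda_{j}}(q_{1}q_{2})^{n_{j}(n_{j}-1)/2}$. The sheaf $T_{i}$ contributes $\det\Gamma(T_{i}) \otimes \det\Gamma(T_{i}(C))^{-1}$, which is the trivial line bundle of weight $q_{i}^{\iota d_{i}}$. By \eqref{eq:index} and $\sum n_{j}=0$, the product of these weights is $\kappa^{\iota}$.

So $\CO(\Theta)$ is numerically trivial on these components, with weight $\kappa^{-1}$. By the Riemann--Roch theorem, twisting by $\CO(m\Theta)$ multiplies their contribution by $\kappa^{-m}$. This proves Proposition~\ref{prop:blowup}.

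\section{Proof of Proposition~\ref{prop:forms}.}
\label{sec:forms}

\subsection{The plain case.}

By \eqref{eq:KV}, it is enough to show that $\Phi_{h^{\vee}}=\Phi_{0}$.

Let $\alpha \in \Delta$ with $n:=\pair{\alpha}{\mu}>0$. The weights $\be^{\alpha}q_{1}^{i}q_{2}^{j}$ of $V_{\mu}$ with $i+j<n-1$ pair off with the weights $\be^{-\alpha}q_{1}^{-i-1}q_{2}^{-j-1}$. There are $n(n-1)/2$ such pairs, each with product $(q_{1}q_{2})^{-1}$. The remaining $n$ weights have product $\be^{n\alpha}(q_{1}q_{2})^{n(n-1)/2}$. By \eqref{eq:index}, $\det V_{\mu}=\be^{h^{\vee}\mu^{\ast}}$. Since $\dim V_{\mu}$ is even, it follows that $\ell_{\mu}^{\dagger}=\be^{h^{\vee}\mu^{\ast}}\ell_{\mu}$.

Together with \eqref{eq:dual}, this shows that $\dagger$ multiplies the $(\mu,d_{1},d_{2})$-term of $\Phi_{0}$ by
\[
\bigl(\be^{-\mu^{\ast}}q_{2}^{d_{1}}q_{1}^{d_{2}}\bigr)^{h^{\vee}}=(q_{1}q_{2})^{h^{\vee}d}\kappa^{-h^{\vee}}.
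\]
Hence $\Phi_{0}^{\dagger}=(q_{1}q_{2})^{h^{\vee}d}\Phi_{h^{\vee}}$. On the other hand, $\Phi_{0}^{\dagger}=(q_{1}q_{2})^{h^{\vee}d}\Phi_{0}$ by \eqref{eq:zero} and \eqref{eq:dual}. So $\Phi_{h^{\vee}}=\Phi_{0}$.

\subsection{The flagged case.}

By Lemma~\ref{lem:K}, every section of $K_{\hY}$ has the form $f\Omega$, where $f \in \BC[Z^{\beta}]$ vanishes on $\partial$. Let $\Sigma$ be a component of $\Theta$. By Section~\ref{sec:blowup}, the birational map from $\hY$ to $Y$ is defined at the generic point of $\Sigma$. The corresponding framed sheaf on $S$ is singular at the origin. Otherwise, the pullback to $\hS$ of the family over the local ring of $\Sigma$ would be a family of framed sheaves which are trivial on $C$. It would coincide with the given family because $M(\hS)$ is separated, and $\Sigma$ would not be a component of $\Theta$.

By Lemma~\ref{lem:online}, $\Sigma$ is mapped into $\partial$, so $\ord_{\Sigma}f \ge 1$. Now \eqref{eq:log} and \eqref{eq:thetaw} give
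\[
\ord_{\Sigma}(f\Omega) \ge 1+\ord_{\Sigma}\Omega \ge \ord_{\Sigma}\textstyle\prod_{s}w_{0,s} \ge \ord_{\Sigma}\Theta.
\]
This proves Proposition~\ref{prop:forms}, and with it Theorem~\ref{thm:main}.

\appendix

\section{Two examples.}
\label{sec:example}

First let $G$ be arbitrary and $d=1$. The nonzero terms of \eqref{eq:recN} have $d_{1}=d_{2}=0$ and $\mu=\eta^{\vee}$ for a long root $\eta$. Then $\kappa=\be^{\eta}q_{1}q_{2}$, and
\[
\ell_{\mu}=(1-\be^{-\eta})(1-\be^{-\eta}q_{1}^{-1})(1-\be^{-\eta}q_{2}^{-1})(1-\be^{\eta}q_{1}q_{2})
\prod_{\pair{\alpha}{\eta^{\vee}}=1}(1-\be^{-\alpha}).
\]
The numerator in \eqref{eq:recN} cancels the second and third factors, so that
\[
\sN_{1}=\frac{1}{(1-q_{1})(1-q_{2})}\sum_{\eta\ \mathrm{long}}
\frac{1}{(1-\be^{\eta}q_{1}q_{2})(1-\be^{-\eta})\prod_{\pair{\alpha}{\eta^{\vee}}=1}(1-\be^{-\alpha})}.
\]
This is the known character of the product of $\BA^{2}$ with the closure of the minimal nilpotent orbit.

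Next let $G=SL_{2}$ and $\beta=c$. Write $q=q_{1}$ and $a_{i}=\be^{\alpha_{i}}$, so that $q_{2}=a_{0}a_{1}$. The inputs of the recursion are
\[
\sJ_{\alpha_{1}^{\vee}}=\frac{1}{(1-q)(1-qa_{1})}, \qquad
\sN_{1}=\frac{1+q_{1}q_{2}}{(1-q_{1})(1-q_{2})(1-q_{1}q_{2}a_{1})(1-q_{1}q_{2}/a_{1})}.
\]
The sum \eqref{eq:recJ} has two nonzero terms. The first has $(\mu,\beta_{1},d_{2})=(0,0,1)$ and $\kappa=a_{0}a_{1}$. The second has $(\mu,\beta_{1},d_{2})=(-\alpha_{1}^{\vee},\alpha_{1}^{\vee},0)$, $\kappa=qa_{0}$, and $\ell_{\mu}'=(1-a_{0}^{-1})(1-qa_{0})$. Thus
\begin{align*}
\sJ_{c} & =\frac{1}{1-q}\left(\frac{1+q}{(1-a_{0}a_{1})(1-qa_{1})(1-q/a_{1})}
+\frac{1}{(1-q)(1-qa_{0})(1-a_{1}/q)}\right) \\
& =\frac{1-q^{2}a_{0}a_{1}}{(1-q)^{2}(1-qa_{0})(1-qa_{1})(1-a_{0}a_{1})}.
\end{align*}
This is the character of the hypersurface $u_{0}u_{1}=v(w_{0}-w_{1})^{2}$ in $\BA^{5}$, where $v$ has weight $q_{2}$, in agreement with the description of this zastava space in \cite{FR}.

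\end{document}
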